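\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hl}{(-\Delta)^{1/2}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Stable solutions for the half-Laplacian]{Stable solutions of half-Laplacian equations are regular up to dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider stable solutions of
\[
\hl u=f(u)\quad\text{in }B_1\subset\R^N,
\]
where $f\in C^1(\R)$ is non-negative and non-decreasing. We prove an interior H\"older estimate, independent of $f$, when $N\le8$. This range is optimal. It was previously known for $N\le4$ and convex $f$. As a corollary, extremal solutions in smooth convex domains are bounded when $N\le 8$. The proof reduces a dual form of the stability inequality to radial problems in the fictitious dimensions $d=8,10,12,\dots$.
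\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of stable solutions to the equation
\begin{equation}\label{eq:main}
\hl u=f(u)\quad\text{in }\Omega\subset\R^N,
\end{equation}
where, here and throughout, $f\in C^1(\R)$ is non-negative and non-decreasing. A solution is stable if the linearized operator $\hl-f'(u)$ is non-negative in $\Omega$.

For the Laplacian, Brezis \cite{Bre03} asked whether stable solutions are bounded in every dimension in which this holds for $f(u)=e^u$. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS20} showed that they are, the range being $N\le9$. For \eqref{eq:main} the exponential nonlinearity has a singular stable solution when $N\ge9$, so the expected range is $N\le8$. Cabr\'e and Sanz-Perela \cite{CS22} proved a universal H\"older estimate for $N\le4$ and non-negative convex $f$. To our knowledge the dimensions $5\le N\le8$ have remained open. In the survey \cite{Cab26}, the optimal dimension for fractional equations with a general nonlinearity is listed as an open problem.

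Our main result, Theorem \ref{thm:main}, gives the optimal dimension for \eqref{eq:main}. If $N\le8$ and $u$ is a stable solution in $B_1$, then
\begin{equation}\label{eq:estimate}
\|u\|_{C^{\alpha}(B_{1/2})}\le C\|u\|_*,\qquad\text{where }\|u\|_*:=\int_{\R^N}\frac{|u(x)|}{(1+|x|)^{N+1}}\,dx
\end{equation}
and $C,\alpha>0$ are absolute constants. We assume neither convexity of $f$ nor symmetry of $u$.

We explain the argument by a formal computation with $\Omega=\R^N$. Let $I:=(-\Delta)^{-1/2}$ and $g:=f(u)$, so that $u=Ig$. Since $f'\ge0$, the inequality $f'(u)\le\hl$ can be inverted as in the Birman--Schwinger principle. This gives
\[
\int\zeta\,I\zeta\,dx\le\int\frac{\zeta^2}{f'(u)}\,dx.
\]
We choose $\zeta=Y\cdot Dg=f'(u)\,Y\cdot Du$, where $Y$ is a vector field. The nonlinearity then disappears and we are left with
\begin{equation}\label{eq:BY}
\B_Y(g):=\int(Y\cdot Dg)\big(I(Y\cdot Dg)-Y\cdot DIg\big)\,dx\le0.
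\end{equation}
Thus we look for vector fields for which the sum of the quadratic forms $\B_Y$ is positive definite. In $\R^8$ we use the weighted dilation and special conformal fields
\begin{equation}\label{eq:fields}
Y_0:=\sqrt5\,|x|^{-7/2}x,\qquad Y_k:=|x|^{-9/2}\big(|x|^2e_k-2x_kx\big),\quad k=1,\dots,8.
\end{equation}

The proof of positivity has a parallel in the work of Siltakoski \cite{Sil19}, who studies an equation in $\R^N$ by identifying it with a one-dimensional radial equation in a fictitious dimension. There the solutions are radial and the fictitious dimension comes from the operator. Here the functions are not radial, and the fictitious dimension comes from Bochner's classical relation: on the spherical harmonics of degree $\ell$, the operator $I$ acts as the radial Riesz potential in dimension $d=N+2\ell$. The form $\sum_k\B_{Y_k}$ therefore splits into one-dimensional forms, each involving the dimensions $d-2$, $d$ and $d+2$. These can be computed explicitly and estimated for all $d$ at once. After localization, the positivity yields a decay estimate for $f(u)$ by hole filling \cite{Wid71}, and \eqref{eq:estimate} follows.

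The field $Y_0$ corresponds to the test function $|x|^{-a}x\cdot Du$ of \cite{CFRS20,CS22}. The new ingredients are the dual inequality \eqref{eq:BY}, which is where we need $f'\ge0$, and its use with the fields $Y_1,\dots,Y_8$, which control the non-radial modes. Summing a second variation over conformal fields is an idea that goes back to Lawson and Simons \cite{LS73}. The diagonalization by spherical harmonics and the Mellin transform is the one used for Hardy inequalities by Herbst \cite{Her77} and Yafaev \cite{Yaf99}.

Stable solutions of fractional equations have mostly been studied in connection with extremal solutions. Ros-Oton and Serra \cite{RS14} proved that the extremal solution for $(-\Delta)^s$ is bounded if $f$ is convex and $N<4s$, or if $ff''/(f')^2$ has a limit at infinity and $N<10s$. For $s=1/2$, dimension eight had been reached under symmetry assumptions: by Ros-Oton \cite{Ros14} for $f(u)=e^u$ in domains that are symmetric and convex in each coordinate direction, and by Sanz-Perela \cite{San18} for radial solutions. See \cite{DDM08,CDDS11} for related results on boundary reactions and the spectral fractional Laplacian. We do not treat $s\ne1/2$.

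Section 2 contains the definitions and the reduction to fictitious dimensions. The quadratic form is studied in Section 3, and the H\"older estimate is proved in Section 4. In Section 5 we verify that the estimate fails when $N\ge9$. An elementary inequality needed in Section 3 is proved in the Appendix.

\section{Preliminaries}

\subsection{Stable solutions}
We use the unitary Fourier transform and write $[\varphi]^2:=\int|\xi||\hat\varphi(\xi)|^2\,d\xi$ for $\varphi\in H^{1/2}(\R^N)$. Unless stated otherwise, $C$ and $c$ denote positive absolute constants.

\begin{defn}
A function $u\in L^\infty_{loc}(\Omega)$ with $\|u\|_*<\infty$ is a \emph{solution} to \eqref{eq:main} in $\Omega$ if
\[
\int_{\R^N}u\,\hl\varphi\,dx=\int_\Omega f(u)\varphi\,dx\quad\text{for all }\varphi\in C_0^\infty(\Omega).
\]
It is \emph{stable} if in addition
\begin{equation}\label{eq:stable}
\int_\Omega f'(u)\varphi^2\,dx\le[\varphi]^2\quad\text{for all }\varphi\in C_0^\infty(\Omega).
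\end{equation}
\end{defn}

By mollification, \eqref{eq:stable} extends to all $\varphi\in H^{1/2}(\R^N)$ with compact support in $\Omega$. If $u$ is a stable solution, then $u(x_0+\rho x)$ is a stable solution with nonlinearity $\rho f$ in the rescaled domain.

We mostly work in $\R^8$, where the Riesz potential is $Ig=K*g$ and $K(x)$ is a positive multiple of $|x|^{-7}$. We use the following standard facts, see e.g.\ \cite{FR24}. If $g$ is bounded and compactly supported, then $Ig$ is H\"older continuous, $Ig\in H^{1/2}(\R^8)$, $\hl Ig=g$ and $[Ig]^2=\int g\,Ig\,dx$. If $g$ is also H\"older continuous, then $Ig\in C^1$. Finally, if $\|h\|_*<\infty$ and $\hl h=0$ in $B_{\rho'}$, then $h$ is smooth there and $\|h\|_{C^2(B_\rho)}\le C(\rho,\rho')\|h\|_*$ for $\rho<\rho'$.

\begin{lem}\label{lem:split}
Let $u$ be a solution to \eqref{eq:main} in $B_R\subset\R^8$. Then $u\in C^1(B_R)$. Moreover, let $\rho<\rho'<R$ and let $\chi\in C_0^\infty(B_R)$ be non-negative with $\chi=1$ in $B_{\rho'}$. Then $g:=\chi f(u)$ and $h:=u-Ig$ satisfy
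\[
\|g\|_{L^1}+\|h\|_{C^2(B_\rho)}\le C(\rho,\rho',\chi)\|u\|_*.
\]
\end{lem}

\begin{proof}
Since $g\ge0$ and $|\hl\chi|\le C(\chi)(1+|x|)^{-9}$, testing the equation with $\chi$ gives the bound for $g$. Since $\|Ig\|_*\le C\|g\|_{L^1}$ and $\hl h=0$ in $B_{\rho'}$, the bound for $h$ follows. As $\rho$ is arbitrary, the identity $u=Ig+h$ shows that $u$ is locally H\"older continuous. Then $g$ is H\"older continuous, and the same identity gives $u\in C^1(B_R)$.
\end{proof}

\subsection{Fictitious dimensions}
We set
\begin{equation}\label{eq:gamma}
\gamma(z):=\sqrt2\,\frac{\Gamma(\frac{z+1}2)}{\Gamma(\frac z2)},\qquad\text{so that}\quad\gamma(z)\gamma(z+1)=z.
\end{equation}
Let $I_d$ denote $(-\Delta)^{-1/2}$ acting on radial functions in $\R^d$. If $P$ is a homogeneous harmonic polynomial of degree $\ell$ in $\R^8$, then Bochner's relation states that
\begin{equation}\label{eq:bochner}
I\big(P\,v(|\cdot|)\big)(x)=P(x)\,(I_dv)(|x|),\qquad d:=8+2\ell,
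\end{equation}
for $v\in C_0^\infty(0,\infty)$. We also have the absolutely convergent integral
\begin{equation}\label{eq:power}
I_d(r^{-z-1})=\frac{r^{-z}}{\gamma(z)\gamma(d-1-z)}\qquad\text{when }0<\re z<d-1.
\end{equation}
For both formulas see \cite[Chapter IV]{SW71} or \cite{DKK17}. We write $x=r\theta$ with $|\theta|=1$ and $t=\log r$. For $\omega\in\R$ we define
\[
\Theta_\ell(\omega):=|\gamma(\ell+\tfrac72+i\omega)|^2,\qquad\Psi_\ell(\omega):=\gamma(\ell-i\omega)\gamma(\ell+7+i\omega).
\]

\begin{lem}\label{lem:mellin}
Let $S$ be a spherical harmonic of degree $\ell$ and let $a\in C_0^\infty(\R)$. Then
\[
I\big(r^{-9/2}a(t)S(\theta)\big)=r^{-7/2}a_1(t)S(\theta),\qquad I\big(r^{-1}a(t)S(\theta)\big)=a_2(t)S(\theta),
\]
where $\widehat{a_1}=\hat a/\Theta_\ell$ and $\widehat{a_2'}=i\omega\hat a/\Psi_\ell$. If $\ell\ge1$, then also $\widehat{a_2}=\hat a/\Psi_\ell$.
\end{lem}

\begin{proof}
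We apply \eqref{eq:bochner} with $P=r^\ell S$ and write $a(t)=(2\pi)^{-1/2}\int\hat a(\omega)r^{i\omega}\,d\omega$. The claims follow from Fubini's theorem and \eqref{eq:power}, with $z=\ell+\frac72-i\omega$ for $a_1$ and $z=\ell-i\omega$ for $a_2$. The latter choice is not allowed if $\ell=0$. In that case we integrate over the line $\im\omega=1$ instead, differentiate in $t$, and then move the line back to the real axis. This is possible because in the strip $0\le\im\omega\le1$ the function $\omega/\Psi_0(\omega)$ is holomorphic with polynomial growth, while $\hat a$ decays rapidly.
\end{proof}

\section{The quadratic form is positive in dimension eight}

In this section we prove that the sum of the forms $\B_{Y_k}$ is positive definite. It is convenient to move all derivatives in \eqref{eq:BY} away from $g$. Given a vector field $Y$, we denote $\delta Y:=Y(x)-Y(y)$ and $Z:=\frac12\dv(Y\otimes Y)$, and define the symmetric kernel
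\begin{align*}
\K_Y(x,y):={}&\tfrac12D^2K(x-y)\,\delta Y\cdot\delta Y+K(x-y)\dv Y(x)\dv Y(y)\\
&+DK(x-y)\cdot\big(Y(x)\dv Y(y)-Y(y)\dv Y(x)+Z(x)-Z(y)\big).
\end{align*}

\begin{thm}\label{thm:positive}
Let $Y_0,\dots,Y_8$ be the fields \eqref{eq:fields}. For every bounded and compactly supported $g:\R^8\to\R$ we have
\[
\sum_{k=0}^8\iint\K_{Y_k}(x,y)g(x)g(y)\,dx\,dy\ge c\iint\frac{g(x)g(y)}{|x|^{7/2}|x-y|^7|y|^{7/2}}\,dx\,dy.
\]
\end{thm}

We first check that $\K_Y$ represents $\B_Y$ and that it is dominated by
\[
\overline\K(x,y):=\min(|x|,|y|)^{-6}\max(|x|,|y|)^{-1}|x-y|^{-7}.
\]
Observe that $\overline\K$ is locally integrable in $\R^8\times\R^8$.

\begin{lem}\label{lem:kernel}
Let $Y$ be smooth in $\R^8\setminus\{0\}$ with $|D^jY(x)|\le A|x|^{-5/2-j}$ for $j=0,1,2$. Then $|\K_Y|\le CA^2\,\overline\K$. If $g\in C_0^1(\R^8)$ and either $g$ or $Y$ vanishes near the origin, then
\begin{equation}\label{eq:kernel}
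\B_Y(g)=\iint\K_Y(x,y)g(x)g(y)\,dx\,dy.
\end{equation}
\end{lem}

\begin{proof}
Let $|x|\le|y|$. If $|x-y|\le|y|/2$, the mean value theorem gives $|\delta Y|\le CA|y|^{-7/2}|x-y|$, and it bounds the factor of $DK$ in $\K_Y$ by $CA^2|y|^{-7}|x-y|$. Hence $|\K_Y|\le CA^2|y|^{-7}|x-y|^{-7}$. Otherwise $|x-y|$ is comparable to $|y|$ and
\[
|\K_Y|\le CA^2\big(|y|^{-9}|x|^{-5}+|y|^{-21/2}|x|^{-7/2}+|y|^{-8}|x|^{-6}\big)\le CA^2|y|^{-8}|x|^{-6}.
\]
This proves the bound.

Both sides of \eqref{eq:kernel} only involve $Y$ on the support of $g$, so we may assume that $Y$ is smooth in $\R^8$. Since $DIg=I(Dg)$, symmetrization in $x$ and $y$ gives
\[
\B_Y(g)=\sum_{i,j}\iint K(x-y)M_{ij}(x,y)D_ig(x)D_jg(y)\,dx\,dy,
\]
where $M:=Y(x)\otimes Y(y)-\frac12Y(x)\otimes Y(x)-\frac12Y(y)\otimes Y(y)$. The symmetric part of $M$ is $-\frac12\delta Y\otimes\delta Y$, and differentiation shows that $\sum_{i,j}\partial_{x_i}\partial_{y_j}(KM_{ij})=\K_Y$ for $x\ne y$. We replace $|x|^{-7}$ in $K$ by $(|x|^2+\varepsilon^2)^{-7/2}$ and integrate by parts in both variables. The resulting kernels obey the above bound uniformly in $\varepsilon$. Thus \eqref{eq:kernel} follows by dominated convergence.
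\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Both kernels in the statement are bounded by $C\overline\K$. By approximation we may therefore assume that $g$ is a finite sum of functions
\begin{equation}\label{eq:mode}
r^{-1}a(t)S(\theta),
\end{equation}
where $a\in C_0^\infty(\R)$ and $S$ runs through a real orthonormal basis of spherical harmonics. Both quadratic forms are invariant under $O(8)$, because an orthogonal change of variables preserves $Y_0$ and mixes $Y_1,\dots,Y_8$ by an orthogonal matrix. By Schur's lemma there are no cross terms between different elements of the basis. Hence it suffices to consider one function \eqref{eq:mode}, with $S$ of degree $\ell$. By Lemma \ref{lem:mellin}, the double integral on the right-hand side is then a fixed multiple of $\int|\hat a|^2/\Theta_\ell\,d\omega$.

We compute the left-hand side using \eqref{eq:kernel}. Let $P:=r^\ell S$ and define on the unit sphere
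\[
S_k^-:=\frac{D_kP}{2\ell+6},\qquad S_k^+:=\theta_kS-S_k^-,\qquad k=1,\dots,8.
\]
These are spherical harmonics of degrees $\ell-1$ and $\ell+1$, and $S_k^-=0$ if $\ell=0$. The $k$th component of the tangential gradient $\nabla_\theta S$ is $(\ell+6)S_k^--\ell S_k^+$. The integral of $|DP|^2$ over the sphere is $\ell^2+\ell(\ell+6)$, and so
\[
\sum_k\|S_k^-\|_{L^2}^2=\frac{\ell}{2\ell+6},\qquad\sum_k\|S_k^+\|_{L^2}^2=\frac{\ell+6}{2\ell+6}.
\]
For $k\ge1$ we have
\begin{align*}
Y_0\cdot Dg&=\sqrt5\,r^{-9/2}(a'-a)S,\\
Y_k\cdot Dg&=r^{-9/2}\big(((\ell+7)a-a')S_k^--((\ell-1)a+a')S_k^+\big).
\end{align*}
Moreover, $\sum_{k\ge1}Y_k\otimes Y_k$ is $r^{-5}$ times the identity matrix. Since $Ig=a_2S$, this gives
\[
\sum_{k=0}^8(Y_k\cdot Dg)(Y_k\cdot DIg)=r^{-8}\big(6(a'-a)a_2'S^2+aa_2|\nabla_\theta S|^2\big).
\]
Since $dx=r^8\,dt\,d\theta$, Lemma \ref{lem:mellin} and Plancherel's theorem now yield
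\[
\sum_{k=0}^8\B_{Y_k}(g)=\int_\R Q_\ell(\omega)|\hat a(\omega)|^2\,d\omega,
\]
where
\begin{equation}\label{eq:Q}
\begin{aligned}
Q_\ell:={}&\frac{5(1+\omega^2)}{\Theta_\ell}+\frac{\ell}{2\ell+6}\,\frac{(\ell+7)^2+\omega^2}{\Theta_{\ell-1}}+\frac{\ell+6}{2\ell+6}\,\frac{(\ell-1)^2+\omega^2}{\Theta_{\ell+1}}\\
&-\re\frac{6\omega^2+\ell(\ell+6)-6i\omega}{\Psi_\ell}.
\end{aligned}
\end{equation}
By Lemma \ref{lem:Q} in the Appendix we have $Q_\ell\ge c/\Theta_\ell$, and the theorem follows.
\end{proof}

\section{Stable solutions are H\"older continuous}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $1\le N\le8$ and let $f\in C^1(\R)$ be non-negative and non-decreasing. If $u$ is a stable solution to \eqref{eq:main} in $B_1\subset\R^N$, then
\[
\|u\|_{C^\alpha(B_{1/2})}\le C\|u\|_*,
\]
where $C>0$ and $\alpha\in(0,1)$ are absolute constants.
\end{thm}

Before the proof we record the application to the problem
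\begin{equation}\label{eq:gelfand}
\hl u=\lambda f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ in }\R^N\setminus\Omega,
\end{equation}
where $\Omega$ is a smooth bounded domain, $f(0)>0$ and $f(t)/t\to\infty$ as $t\to\infty$. By \cite{RS14} there is $\lambda^*\in(0,\infty)$ such that \eqref{eq:gelfand} has a minimal solution $u_\lambda$ for $0<\lambda<\lambda^*$ and no bounded solution for $\lambda>\lambda^*$. The functions $u_\lambda$ are positive, bounded and stable. As $\lambda\uparrow\lambda^*$ they increase to the \emph{extremal solution} $u^*\in L^1(\Omega)$.

\begin{cor}
If $N\le8$, then $u^*\in C^\alpha_{loc}(\Omega)$. If in addition $\Omega$ is convex, then $u^*\in L^\infty(\Omega)$.
\end{cor}

\begin{proof}
Since $\|u_\lambda\|_{L^1}\le\|u^*\|_{L^1}$, Theorem \ref{thm:main} bounds $u_\lambda$ in $C^\alpha_{loc}(\Omega)$ uniformly in $\lambda$. If $\Omega$ is convex, it is shown in \cite{RS14} by moving planes that $u_\lambda\le C(\Omega)\|u_\lambda\|_{L^1}$ in a neighborhood of $\partial\Omega$ that depends only on $\Omega$. We let $\lambda\uparrow\lambda^*$.
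\end{proof}

The proof of Theorem \ref{thm:main} starts with a local version of the dual inequality.

\begin{lem}\label{lem:dual}
Let $u$ be a stable solution to \eqref{eq:main} in $B_2\subset\R^8$, and let $\chi\in C_0^\infty(B_1)$ with $\chi=1$ in $B_{1/2}$. If $\eta$ is continuous with compact support in $B_{1/2}$ and $\zeta:=f'(u)\eta$, then
\[
\int\zeta\,I\zeta\,dx\le\int\zeta\eta\,dx+[(1-\chi)I\zeta]^2.
\]
\end{lem}

\begin{proof}
Let $v:=I\zeta$. The functions $v$ and $(1-\chi)v$ are orthogonal with respect to $[\,\cdot\,]$, since $\int\zeta(1-\chi)v\,dx=0$. Hence $[\chi v]^2=[v]^2+[(1-\chi)v]^2$. Using $f'\ge0$ and then \eqref{eq:stable}, we obtain
\begin{align*}
2[v]^2=2\int f'(u)\eta\,\chi v\,dx&\le\int f'(u)\eta^2\,dx+\int f'(u)(\chi v)^2\,dx\\
&\le\int\zeta\eta\,dx+[v]^2+[(1-\chi)v]^2.
\end{align*}
This is the claim, because $[v]^2=\int\zeta\,I\zeta\,dx$.
\end{proof}

Together with Theorem \ref{thm:positive}, this gives a decay estimate at the origin.

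\begin{lem}\label{lem:decay}
There is an absolute constant $\alpha\in(0,1)$ such that every stable solution $u$ to \eqref{eq:main} in $B_2\subset\R^8$ satisfies
\[
|u(0)|+\sup_{0<r\le1/2}r^{-7-\alpha}\int_{B_r}f(u)\,dx\le C\|u\|_*^{1/2}\big(\|u\|_*+\|u\|_{L^\infty(B_1)}\big)^{1/2}.
\]
\end{lem}

\begin{proof}
\textbf{(Step 1)} Fix $\chi$ as in Lemma \ref{lem:dual} with $0\le\chi\le1$. Set $g:=\chi f(u)$ and $h:=u-Ig$. By Lemma \ref{lem:split} we have $0\le g\in C_0^1(B_1)$ and
\begin{equation}\label{eq:h}
\|g\|_{L^1}+\|h\|_{C^2(B_{1/4})}\le C\|u\|_*.
\end{equation}
For integers $j,n\ge0$ we define $A_j:=B_{2^{-j}}\setminus B_{2^{-j-1}}$ and
\[
E_j:=2^{7j}\iint_{A_j\times A_j}\frac{g(x)g(y)}{|x-y|^7}\,dx\,dy,\qquad T_n:=\sum_{j\ge0}2^{-|j-n|}E_j^{1/2}.
\]
Then $E_j\le C4^{-j}\|g\|_{L^\infty}^2$, so all sums below are finite. Since $g\ge0$, we have
\begin{equation}\label{eq:mass}
2^{7j}\int_{A_j}g\,dx\le CE_j^{1/2},\qquad\text{and hence}\quad\int_{B_{2^{1-n}}}\frac{g}{|x|^6}\,dx\le C2^{-n}T_n.
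\end{equation}
Furthermore,
\begin{equation}\label{eq:offdiag}
\iint_{A_i\times A_j}\overline\K(x,y)g(x)g(y)\,dx\,dy\le C2^{-|i-j|}(E_iE_j)^{1/2}.
\end{equation}
Indeed, if $i\ge j+2$, then $\overline\K\le C2^{6i+8j}$ in $A_i\times A_j$ and we use \eqref{eq:mass}. If $|i-j|\le1$, we use the Cauchy--Schwarz inequality for the positive definite kernel $|x-y|^{-7}$.

\textbf{(Step 2)} We claim that for all $n\ge3$
\begin{equation}\label{eq:hole}
\sum_{j\ge n}E_j\le C\sum_{j\ge0}2^{-|j-n|}E_j+C4^{-n}\|u\|_*^2.
\end{equation}
For small $\varepsilon>0$, take $\psi\in C_0^\infty(B_{2^{1-n}}\setminus\{0\})$ such that $\psi=1$ in $B_{2^{-n}}\setminus B_\varepsilon$ and $|D^j\psi|\le C|x|^{-j}$ for $j\le2$. Let $Y:=\psi Y_k$, where $0\le k\le8$. We apply Lemma \ref{lem:dual} with $\eta=Y\cdot Du$, for which $\zeta=Y\cdot Dg$. Since $u=Ig+h$, we get
\[
\B_Y(g)\le\int(Y\cdot Dg)(Y\cdot Dh)\,dx+[(1-\chi)I\zeta]^2.
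\]
By \eqref{eq:h} and \eqref{eq:mass}, the first term on the right equals
\[
-\int g\dv\big((Y\cdot Dh)Y\big)\,dx\le C\|u\|_*2^{-n}T_n.
\]
For $|x|\ge1/2$ we have $I\zeta(x)=-\int g(y)\dv_y(K(x-y)Y(y))\,dy$, where $Y$ is supported in $B_{1/4}$. Thus \eqref{eq:mass} gives $|I\zeta|+|DI\zeta|\le CT_n|x|^{-7}$ for such $x$, and therefore $[(1-\chi)I\zeta]\le\|(1-\chi)I\zeta\|_{H^1}\le CT_n$. By Lemma \ref{lem:kernel} we conclude that
\begin{equation}\label{eq:cut}
\iint\K_Y(x,y)g(x)g(y)\,dx\,dy\le CT_n^2+C4^{-n}\|u\|_*^2.
\end{equation}

We have $|\K_Y|\le C\overline\K$, and $\K_Y$ vanishes if both $x$ and $y$ lie outside $B_{2^{1-n}}$. By \eqref{eq:offdiag}, the part of the integral \eqref{eq:cut} over the complement of $B_{2^{-n}}\times B_{2^{-n}}$ is therefore bounded in absolute value by
\[
C\sum_{j\le n-1\le i}2^{-(i-j)}(E_iE_j)^{1/2}\le CT_n^2.
\]
In $B_{2^{-n}}\times B_{2^{-n}}$ we let $\varepsilon\to0$ using dominated convergence. Summing over $k$, we arrive at
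\[
\sum_{k=0}^8\iint_{B_{2^{-n}}\times B_{2^{-n}}}\K_{Y_k}(x,y)g(x)g(y)\,dx\,dy\le CT_n^2+C4^{-n}\|u\|_*^2.
\]
Theorem \ref{thm:positive}, applied to the restriction of $g$ to $B_{2^{-n}}$, shows that the left-hand side is at least $c\sum_{j\ge n}E_j$. Since $T_n^2\le3\sum_j2^{-|j-n|}E_j$, this proves \eqref{eq:hole}.

\textbf{(Step 3)} Let $J\ge2$ be an integer. We multiply \eqref{eq:hole} by $2^{n/J}$ and sum over $n\ge3$. Since $\sum_{n=3}^j2^{n/J}\ge\frac J22^{j/J}$ when $j\ge J+2$, we obtain
\[
\frac J2\sum_{j\ge J+2}2^{j/J}E_j\le C_1\sum_{j\ge0}2^{j/J}E_j+C_1\|u\|_*^2,
\]
where $C_1$ does not depend on $J$. We fix $J\ge2C_1+2$, set $\alpha:=1/(2J)$ and absorb the terms with $j\ge J+2$. This gives
\begin{equation}\label{eq:decay}
\sum_{j\ge0}2^{2\alpha j}E_j\le C\sum_{j\le J+1}E_j+C\|u\|_*^2\le C\int g\,Ig\,dx+C\|u\|_*^2.
\end{equation}
Take a non-negative $\tilde\chi\in C_0^\infty(B_2)$ with $\tilde\chi=1$ in $B_{3/2}$. By Lemma \ref{lem:split} we have $Ig\le I(\tilde\chi f(u))\le|u|+C\|u\|_*$ in $B_1$. Hence, by \eqref{eq:h}, the right-hand side of \eqref{eq:decay} is at most $CL^2$, where $L^2:=\|u\|_*(\|u\|_*+\|u\|_{L^\infty(B_1)})$. Now \eqref{eq:mass} yields
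\[
2^{7j}\int_{A_j}g\,dx\le C2^{-\alpha j}L.
\]
The lemma follows by summation, since $g=f(u)$ in $B_{1/2}$ and $u(0)=Ig(0)+h(0)$.
\end{proof}

It remains to remove the $L^\infty$ norm from the right-hand side.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $N=8$. Indeed, if $N<8$, let $\tilde u(x,x'):=u(x)$ for $x'\in\R^{8-N}$. Integrating test functions in $x'$ shows that $\tilde u$ is a solution in $B_1\times\R^{8-N}$. It is stable, as we see by applying \eqref{eq:stable} for each $x'$ and using $|\xi|\le|(\xi,\xi')|$. Moreover, $\|\tilde u\|_*\le C\|u\|_*$.

Let $M:=\sup_{|x|<7/8}(7/8-|x|)^8|u(x)|$, which is finite. Given $x_0\in B_{7/8}$, set $\rho:=(7/8-|x_0|)/2$. Then $v(x):=u(x_0+\rho x)$ is a stable solution in $B_2$ with nonlinearity $\rho f$, and
\[
\|v\|_*\le C\rho^{-8}\|u\|_*,\qquad\|v\|_{L^\infty(B_1)}\le\rho^{-8}M.
\]
Applying Lemma \ref{lem:decay} to $v$ and taking the supremum over $x_0$, we find that $M^2\le C\|u\|_*(\|u\|_*+M)$. Thus $M\le C\|u\|_*$.

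Now take $\chi\in C_0^\infty(B_{3/4})$ with $0\le\chi\le1$ and $\chi=1$ in $B_{5/8}$, and let $g:=\chi f(u)$. For $x_0\in B_{3/4}$ we have $\rho\ge1/16$. Hence Lemma \ref{lem:decay} for small radii and Lemma \ref{lem:split} for large radii give
\[
\int_{B_r(x)}g\,dy\le C\|u\|_*\,r^{7+\alpha}\quad\text{for all }x\in\R^8\text{ and }r>0.
\]
If $|x-x'|=\varepsilon$, then summation over dyadic annuli yields
\begin{align*}
|Ig(x)-Ig(x')|\le{}&C\int_{B_{2\varepsilon}(x)}\frac{g(y)}{|x-y|^7}\,dy+C\int_{B_{3\varepsilon}(x')}\frac{g(y)}{|x'-y|^7}\,dy\\
&+C\varepsilon\int_{\R^8\setminus B_{2\varepsilon}(x)}\frac{g(y)}{|x-y|^8}\,dy\le C\|u\|_*\,\varepsilon^\alpha.
\end{align*}
Since $\|u-Ig\|_{C^2(B_{1/2})}\le C\|u\|_*$ by Lemma \ref{lem:split}, the theorem is proved.
\end{proof}

\section{The case $N\ge9$}

It is well known that $-\log|x|$ is a singular stable solution in high dimensions, see \cite{Ros14,RS14}. For completeness we show that it is a limit of bounded stable solutions, so that \eqref{eq:estimate} fails for $N\ge9$. By adding variables, it suffices to consider $N=9$.

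\begin{example}
Let $N=9$ and $\bar u(x):=-\log|x|$. By \eqref{eq:power} we have $\hl r^{-z}=\gamma(z)\gamma(8-z)r^{-z-1}$. Dividing by $z$ and letting $z\downarrow0$ gives
\[
\hl\bar u=\frac{\mu}{|x|}=\mu e^{\bar u},\qquad\mu:=\frac{\gamma(8)}{\gamma(1)}=\frac{35\pi}{32}.
\]
Hardy's inequality \cite{Her77} states that $\gamma(4)^2\int\varphi^2|x|^{-1}\,dx\le[\varphi]^2$, and $\gamma(4)^2=36\pi/32>\mu$.

Let $f_j(t):=\mu e^t/(1+e^t/j)$. These functions are bounded, positive, and increasing in both $t$ and $j$. Let $G$ be the Green operator of $\hl$ in $B_1$ and set $h:=\bar u-G(\mu e^{\bar u})$, which is smooth in $B_1$. Monotone iteration starting from $h$ produces solutions of $u_j=h+Gf_j(u_j)$ with $h\le u_j\le u_{j+1}\le\bar u$. They are locally bounded in $B_1$, and they are stable because $f_j'(u_j)\le\mu e^{\bar u}$.

Let $w:=\bar u-\lim_ju_j\ge0$. Then $w=G(\mu|x|^{-1}(1-e^{-w}))$. Hence $w\in H^{1/2}$ and
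\[
[w]^2=\mu\int\frac{(1-e^{-w})w}{|x|}\,dx\le\mu\int\frac{w^2}{|x|}\,dx\le\frac{35}{36}[w]^2.
\]
Thus $w=0$. Consequently $\|u_j\|_{L^\infty(B_{1/2})}\to\infty$, while $\|u_j\|_*$ stays bounded.
\end{example}

\appendix
\section{Some estimates for the multiplier}

Here we prove the lower bound for the function $Q_\ell$ in \eqref{eq:Q}. All decimal numbers are exact. With $m:=\ell+3=(d-2)/2$, we denote
\[
w:=m+i\omega,\qquad y:=\omega^2,\qquad R:=|w|^2=m^2+y,\qquad\sigma:=R-9=y+\ell(\ell+6)
\]
and
\[
q_k:=|w^2-k|^2=(R-k)^2+4ky,\qquad\tau:=\Theta_\ell/|w|=|\gamma(w+\tfrac12)^2/w|.
\]
The quantity $\tau$ is the only transcendental one that we need to estimate.

\begin{lem}\label{lem:tau}
We have $\log\tau\le1/(7R)$. If $y\le R/5$, then $\log\tau\ge0$.
\end{lem}

\begin{proof}
Let $\phi(t):=1/\cosh(t/2)$. By Gauss's integral for $\Gamma'/\Gamma$, the logarithmic derivative of $\gamma(w+\frac12)^2$ is $\int_0^\infty e^{-wt}\phi(t)\,dt$. Since $\gamma(w+\frac12)^2/w\to1$ as $w\to+\infty$, it follows that
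\[
\log\tau=\re\int_0^\infty e^{-wt}k(t)\,dt,\qquad k(t):=\frac{1-\phi(t)}t=-\int_0^1\phi'(st)\,ds.
\]
The Fourier transform of $\phi$ is positive, so $|\phi^{(4)}|\le\phi^{(4)}(0)=5/16$ and $|k'''|\le5/64$. Also $k(0)=k''(0)=0$ and $k'(0)=1/8$. Integrating by parts twice and using $|k''(t)|\le5t/64$ and $m\ge3$, we get
\[
\Big|\log\tau-\frac{R-2y}{8R^2}\Big|=\Big|\log\tau-\re\frac1{8w^2}\Big|\le\frac5{64m^2R}\le\frac1{100R}.
\]
Both claims follow.
\end{proof}

\begin{lem}\label{lem:Q}
There is $c>0$ such that $Q_\ell(\omega)\ge c/\Theta_\ell(\omega)$ for all $\ell\ge0$ and $\omega\ne0$.
\end{lem}

\begin{proof}
\textbf{(Step 1)} We reduce the claim to an algebraic inequality. By \eqref{eq:gamma} we have $\Theta_\ell\Theta_{\ell\pm1}=|w\pm\frac12|^2$ and
\[
|\Psi_\ell|^2=|\gamma(w-3)\gamma(w+4)|^2=\Big|\frac{(w^2-1)(w^2-9)}{w(w^2-4)}\Big|^2=\frac{q_1q_9}{Rq_4}.
\]
Bounding the real part in \eqref{eq:Q} by the modulus, we obtain $|w|Q_\ell\ge U-V$, where
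\[
U:=\frac a\tau+b\tau,\qquad V:=\Big(\frac{XW}{q_9}\Big)^{1/2},\qquad X:=(\sigma+5y)^2+36y,\qquad W:=\frac{R^2q_4}{q_1},
\]
$a:=5(y+1)$, and
\begin{equation}\label{eq:b}
\begin{aligned}
b:={}&R\Big(\frac{m-3}{2m}\,\frac{(m+4)^2+y}{(m-\frac12)^2+y}+\frac{m+3}{2m}\,\frac{(m-4)^2+y}{(m+\frac12)^2+y}\Big)\\
={}&\frac{R}{q_{1/4}}\Big(R^2-\frac{11}4R-8y-50\Big)=R-\frac R{q_{1/4}}\Big(\frac94R+9y+\frac{801}{16}\Big).
\end{aligned}
\end{equation}
By the proof of Lemma \ref{lem:tau}, $\tau$ is bounded away from zero. Hence it suffices to show that $U-V\ge c$.

Since $a,b>0$, we have $U\ge a+b-(a-b)\log\tau$. If $a<b$, then $y<R/5$ because $b<R$. Thus in every case Lemma \ref{lem:tau} gives
\begin{equation}\label{eq:U}
U\ge a+b-\frac{(a-b)_+}{7R}.
\end{equation}

\textbf{(Step 2)} Let $\ell=0$. Then $R=y+9$ and $b=R(y+1)/(R+\frac{13}4)$. By \eqref{eq:U},
\[
U\ge6(y+1)(1-\eta),\qquad\text{where }6\eta:=\frac{13}{4R+13}+\frac5{7R}.
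\]
We have $\eta\le0.058$, so $(1-\eta)^{-2}\le1+2.2\eta$ by convexity. The function $6\eta R^2$ is less than $28$ at $R=9$ and its derivative is less than $4$. Therefore
\[
U\ge6(y+1)\Big(1+\frac{1.5y+10.3}{R^2}\Big)^{-1/2}.
\]
On the other hand, comparing coefficients gives $(y+4)(y+16)(y+36)\ge(y+25)(R^2+9y+11)$. Hence
\[
V=6(y+1)R\Big(\frac{y+25}{(y+4)(y+16)(y+36)}\Big)^{1/2}\le6(y+1)\Big(1+\frac{9y+11}{R^2}\Big)^{-1/2}.
\]
It follows that $U-V\ge c(y+1)^2/R^2\ge c/81$.

\textbf{(Step 3)} From now on $\ell\ge1$, so that $R\ge y+16$. Since $q_{1/4}\ge R(R-\frac12)$, formula \eqref{eq:b} gives
\[
b\ge R-\frac94-\frac{9y+819/16}{R-\frac12}\ge y+\frac{19}4.
\]
In particular $a-b\le4y+\frac14$, and \eqref{eq:U} implies
\[
U\ge U_0:=\sigma+5y+\delta,\qquad\delta:=11.75-\frac{9.6y+51.25}{\sigma+8.5}\in(0,12).
\]
Next we estimate $W$. Let $v:=\re(w^2-1)$. From $w^2(w^2-4)=(w^2-1)(w^2-3)-3$ we find
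\[
W=q_3+\beta=q_9+12\sigma-24y+36+\beta,\qquad\beta:=6+\frac{9+12v-12v^2}{q_1}.
\]
If $\ell\ge2$, then $\beta\le6+12/q_1\le6.5$. If $\ell=1$, then $v=15-y$ and
\[
(y-1-\beta)q_1=y^3+39y^2-361y+936>0,
\]
since $361^2<4\cdot39\cdot936$. Thus $W\le q_9+e$, where
\[
e:=119-11y\ \text{ if }\ell=1,\qquad e:=12\sigma-24y+42.5\ \text{ if }\ell\ge2.
\]
Using $\delta^2\ge17\delta-72.25$, we obtain
\[
U_0^2-V^2\ge2\delta(\sigma+5y+8.5)-72.25-36y-\frac{eX}{q_9}.
\]
The sum of the first three terms on the right, multiplied by $\sigma+8.5$, equals
\[
23.5\sigma^2+62.3\sigma y-96y^2+224.75\sigma+17.05y+212.5.
\]
Consequently $U_0^2-V^2\ge\Pi/((\sigma+8.5)q_9)$, where $q_9=\sigma^2+36y$ and
\[
\Pi:=\big(23.5\sigma^2+62\sigma y-96y^2+224\sigma+17y+212\big)q_9-e(\sigma+8.5)X.
\]
It now suffices to prove that $\Pi\ge c\sigma^4$. Indeed, $\sigma\ge y+7$, so this gives $U_0^2-V^2\ge c\sigma$ and $U_0+V\le2U_0\le C\sigma$, and hence $U-V\ge c$.

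\textbf{(Step 4)} Let $\ell=1$. Then $\sigma=y+7$. Expanding and using $y^3\ge4y^2-4y$, we get
\begin{align*}
\Pi&=385.5y^4+3653y^3-7066y^2-23045.5y+53263\\
&\ge385.5y^4+\big(7546y^2-37657.5y+53263\big).
\end{align*}
The quadratic polynomial in parentheses has negative discriminant, so $\Pi\ge c\sigma^4$.

\textbf{(Step 5)} Let $\ell\ge2$. Then $\sigma\ge16$ and $\kappa:=y/\sigma\in[0,1]$. Expanding gives $\Pi/\sigma^4=p_0+p_1/\sigma-p_2/\sigma^2-p_3/\sigma^3$, where
\begin{align*}
p_0&=11.5-34\kappa-156\kappa^2+600\kappa^3,&p_2&=149.25+750.5\kappa+1075.25\kappa^2,\\
p_1&=79.5-810\kappa+1523.5\kappa^2+1644\kappa^3,&p_3&=5373\kappa.
\end{align*}
From $\kappa(\kappa-\frac15)^2\ge0$ we get $p_1+9\ge88.5-876\kappa+2181\kappa^2$. This is positive, since its discriminant is negative. Using $\sigma\ge16$ and then $\kappa(\kappa-\frac14)^2\ge0$, we conclude that
\begin{align*}
\frac{\Pi}{\sigma^4}\ge p_0-\frac9{16}-\frac{p_2}{256}-\frac{p_3}{4096}&\ge10.35-38.25\kappa-160.3\kappa^2+600\kappa^3\\
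&\ge10.35-75.75\kappa+139.7\kappa^2.
\end{align*}
The last polynomial has a positive minimum, because $75.75^2<5739<4\cdot10.35\cdot139.7$. This completes the proof.
\end{proof}

\begin{thebibliography}{CDDS11}

\bibitem[Bre03]{Bre03} H. Brezis. Is there failure of the inverse function theorem? In \emph{Morse theory, minimax theory and their applications to nonlinear differential equations}, pages 23--33. International Press, 2003.

\bibitem[Cab26]{Cab26} X. Cabr\'e. Stable solutions to reaction-diffusion elliptic problems. arXiv:2603.03161, 2026.

\bibitem[CFRS20]{CFRS20} X. Cabr\'e, A. Figalli, X. Ros-Oton, and J. Serra. Stable solutions to semilinear elliptic equations are smooth up to dimension 9. \emph{Acta Math.}, 224:187--252, 2020.

\bibitem[CS22]{CS22} X. Cabr\'e and T. Sanz-Perela. A universal H\"older estimate up to dimension 4 for stable solutions to half-Laplacian semilinear equations. \emph{J. Differential Equations}, 317:153--195, 2022.

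\bibitem[CDDS11]{CDDS11} A. Capella, J. D\'avila, L. Dupaigne, and Y. Sire. Regularity of radial extremal solutions for some non-local semilinear equations. \emph{Comm. Partial Differential Equations}, 36:1353--1384, 2011.

\bibitem[DDM08]{DDM08} J. D\'avila, L. Dupaigne, and M. Montenegro. The extremal solution of a boundary reaction problem. \emph{Commun. Pure Appl. Anal.}, 7:795--817, 2008.

\bibitem[DKK17]{DKK17} B. Dyda, A. Kuznetsov, and M. Kwa\'snicki. Fractional Laplace operator and Meijer G-function. \emph{Constr. Approx.}, 45:427--448, 2017.

\bibitem[FR24]{FR24} X. Fern\'andez-Real and X. Ros-Oton. \emph{Integro-differential elliptic equations}. Birkh\"auser, 2024.

\bibitem[Her77]{Her77} I. W. Herbst. Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$. \emph{Comm. Math. Phys.}, 53:285--294, 1977.

\bibitem[LS73]{LS73} H. B. Lawson and J. Simons. On stable currents and their application to global problems in real and complex geometry. \emph{Ann. of Math.}, 98:427--450, 1973.

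\bibitem[Ros14]{Ros14} X. Ros-Oton. Regularity for the fractional Gelfand problem up to dimension 7. \emph{J. Math. Anal. Appl.}, 419:10--19, 2014.

\bibitem[RS14]{RS14} X. Ros-Oton and J. Serra. The extremal solution for the fractional Laplacian. \emph{Calc. Var. Partial Differential Equations}, 50:723--750, 2014.

\bibitem[San18]{San18} T. Sanz-Perela. Regularity of radial stable solutions to semilinear elliptic equations for the fractional Laplacian. \emph{Commun. Pure Appl. Anal.}, 17:2547--2575, 2018.

\bibitem[Sil19]{Sil19} J. Siltakoski. Equivalence between radial solutions of different non-homogeneous $p$-Laplacian type equations. arXiv preprint, 2019.

\bibitem[SW71]{SW71} E. M. Stein and G. Weiss. \emph{Introduction to Fourier analysis on Euclidean spaces}. Princeton University Press, 1971.

\bibitem[Wid71]{Wid71} K.-O. Widman. H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.}, 5:299--308, 1971.

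\bibitem[Yaf99]{Yaf99} D. Yafaev. Sharp constants in the Hardy--Rellich inequalities. \emph{J. Funct. Anal.}, 168:121--144, 1999.

\end{thebibliography}

\end{document}
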